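# Needle sequences for the p-Laplacian: Runge approximation, localized potentials, and the shape of an inclusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Runge's approximation theorem for $p$-harmonic functions, for all $n\ge2$ and $1<p<\infty$. We construct localized potentials for the $p$-Laplace equation, a question left open by Brander, Harrach, Kar and Salo. As a consequence, measurements on an arbitrarily small boundary patch determine the outer shape of an inclusion. Earlier results gave its convex hull from data on the whole boundary. The same measurements determine a piecewise constant conductivity with unknown interfaces. The proofs use neither linearization nor unique continuation.

## 1. Introduction

Throughout, $n\ge 2$, $1<p<\infty$, $q=p/(p-1)$ and $A(\xi)=|\xi|^{p-2}\xi$. A function is *$p$-harmonic* if it is a weak solution of $\operatorname{div}A(\nabla u)=0$.

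Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. For measurable $\sigma:\Omega\to[0,\infty]$ put
$$
\mathcal E_\sigma(f)=\inf\Big\{\int_\Omega\sigma|\nabla v|^p:\ v\in f+W^{1,p}_0(\Omega)\Big\},\qquad 0\cdot\infty=0 .
$$
Write $\sigma\in L^\infty_+$ if $\sigma$ and $1/\sigma$ are bounded. In that case the minimizer solves $\operatorname{div}(\sigma A(\nabla v))=0$, and $\mathcal E_\sigma(f)=\langle\Lambda_\sigma f,f\rangle$, where $\Lambda_\sigma$ is the nonlinear Dirichlet-to-Neumann map. The values $0$ and $\infty$ model perfect insulators and perfect conductors. The $p$-Calderón problem of Salo and Zhong [22] asks what these data reveal about $\sigma$.

### 1.1 Previous results

For $p=2$, piecewise analytic conductivities and the shapes of inclusions are determined using Runge approximation or localized potentials [16, 10, 12, 6]. Both tools are proved by linear duality and unique continuation. For $p\ne2$ that duality is unavailable, and unique continuation is a long-standing open problem when $n\geq3$. The best results we know for $p\neq2$ are the following.

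* Brander, Kar and Salo [5] recovered the **convex hull** of an inclusion. Brander, Harrach, Kar and Salo [3] did so for every $\sigma\in L^\infty_+$ with $\sigma\ge1$ or $\sigma\le1$. They identify the obstacle to finding the exact shape: "it is not known if localized potentials exist in the present nonlinear model".
* Brander, Ilmavirta and Kar [4] obtained convex enclosures of perfectly conducting or insulating inclusions.
* Piscitelli, Mottola and Tamburrino [18] (August 2026) treat more general materials. They obtain the outer support for $p=2$, but still the convex hull for $p\ne2$. They also note the lack of a converse monotonicity theorem for the $p$-Laplacian with perfectly conducting or insulating inclusions.
* **Smooth** weights are determined by full boundary data. This is due to Cârstea and Feizmohammadi [7] for $n=2$. For $n\ge3$ it is due to Qiu, Xu, Zhao and Zhou [20], who report that a preprint of Colbrook states the same result. See [11, 17] for earlier partial results. These theorems do not cover discontinuous weights.

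### 1.2 New results

Put $\|v\|_{C^1(K)}=\sup_K(|v|+|\nabla v|)$.

**Theorem 1 (Runge approximation).** *Let $V\subset\mathbb R^n$ be open and $K\subset V$ compact. Assume that every bounded component of $\mathbb R^n\setminus K$ contains a point outside $V$. If $u$ is $p$-harmonic near $K$ and $\varepsilon>0$, there is a $p$-harmonic function $v$ on $V$ with $\|v-u\|_{C^1(K)}<\varepsilon$. In particular, if $\mathbb R^n\setminus K$ is connected, $v$ can be taken $p$-harmonic on all of $\mathbb R^n$.*

This is the classical hypothesis for harmonic functions. Nothing is assumed about critical points of $u$. To our knowledge the theorem is new for every $p\ne2$ and every $n\ge2$.

Fix a nonempty relatively open set $\Gamma\subset\partial\Omega$, and let
$$\mathcal D_\Gamma=\{f\in C_c^\infty(\mathbb R^n):\operatorname{supp}f\cap\partial\Omega\subset\Gamma\}.$$
A *window* is a bounded connected open neighbourhood $N$ of a point of $\Gamma$ such that $N\cap\partial\Omega\subset\Gamma$ and $N\cap\Omega$ is connected. Every point of $\Gamma$ has arbitrarily small windows, and every window contains a ball outside $\overline\Omega$. A *corridor* is a connected open set $O\subset\Omega$ containing $N\cap\Omega$ for some window $N$. It may be as thin and winding as we like.

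A function $\sigma\in L^\infty_+(O)$ is *piecewise constant* in an open set $O$ if, apart from a set $S$ with $\mathcal H^{n-1}(S)=0$, each $x\in O$ is of one of two kinds:

1. $\sigma$ is a.e. constant near $x$;
2. $x$ is a *jump point*: in suitable orthonormal coordinates $x$ lies on a Lipschitz graph, and near $x$ the function $\sigma$ equals one constant above the graph and a different constant below it.

We always take $S$ to be the set of points of neither kind, so $S$ is relatively closed. We call $\sigma$ *simple* in a corridor $O$ if it is piecewise constant in $O$ and constant on $N\cap\Omega$ for some window $N$ with $N\cap\Omega\subset O$. The basic example is $\sigma=1$ on $O$.

**Theorem 2 (localized potentials).** *Let $\sigma\in L^\infty_+(\Omega)$ be simple in a corridor $O$. Let $B\Subset O$ be a ball such that $\sigma$ is constant near $\overline B$. Then there are solutions $v_j$ of $\operatorname{div}(\sigma A(\nabla v_j))=0$ in $\Omega$, with boundary values in $\mathcal D_\Gamma$, such that*
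$$
\int_{\Omega\setminus O}|\nabla v_j|^p\to0,\qquad \int_M|\nabla v_j|^p\to\infty\quad\text{for every measurable }M\subset B\text{ with }|M|>0 .
$$

For a corridor $O$, let $\mathcal E_{O,0}$ and $\mathcal E_{O,\infty}$ be the energies of the weights that equal $1$ on $O$ and equal $0$, respectively $\infty$, on $\Omega\setminus O$.

**Theorem 3 (shape reconstruction).** *Let $\sigma:\Omega\to[0,\infty]$ be measurable. Assume that each point of $\overline\Omega$ has a neighbourhood in which $\sigma\ge1$ a.e. or $\sigma\le1$ a.e. Then for every corridor $O$,*
$$
\sigma=1\text{ a.e. in }O\iff \mathcal E_{O,0}(f)\le\mathcal E_\sigma(f)\le\mathcal E_{O,\infty}(f)\quad\text{for all }f\in\mathcal D_\Gamma .
$$
*In particular, suppose $D=\operatorname{ess\,supp}(\sigma-1)$ is compact in $\Omega$ and $\Omega\setminus D$ is connected. Then $\Omega\setminus D$ is the union of the corridors that pass this test.*

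No regularity of $D$ and no jump of $\sigma$ is required. Different parts of $D$ may have different signs, and may be perfectly conducting or insulating. For $p=2$, tests of this form appear in [12, 6].

**Theorem 4 (uniqueness).** *Let $\sigma_0,\sigma_1$ be piecewise constant in $\Omega$. Assume that, for each $i$, the points of $\Gamma$ near which $\sigma_i$ is constant are dense in $\Gamma$. If $\mathcal E_{\sigma_0}=\mathcal E_{\sigma_1}$ on $\mathcal D_\Gamma$, then $\sigma_0=\sigma_1$ a.e.*

The interfaces are unknown, and the conductivities need not be ordered.

### 1.3 The idea

In [13], Ikehata probes a body with *needle sequences*. These are solutions that converge away from a curve entering from the boundary, and blow up on that curve. An energy identity then turns their behaviour into information about an obstacle. His equation is linear, and his needle sequences come from the linear Runge theorem; see also [14].

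We reverse this logic. We build solutions that are uncontrolled only along thin needles, and combine them using an energy identity that is insensitive to how large they are there. Exact solutions inside the needles come from a planar problem (Section 3). A bundle of parallel needles can absorb an arbitrary error and carry it to the end of a box (Section 4). Repeating this moves the error out of the domain. Runge's theorem follows, and with it the probe method for the $p$-Laplacian (Section 7).

## 2. Preliminaries and the energy identity

We use four standard facts.

**(F1)** $p$-harmonic functions are $C^1$. A sequence of them that is bounded in $L^p_{\rm loc}$ has a subsequence converging in $C^1_{\rm loc}$ to a $p$-harmonic function. This follows from the interior $C^{1,\alpha}$ estimate [8].

**(F2)** On a bounded Lipschitz domain, every $g\in L^q$ with integral zero equals $\operatorname{div}Y$ for some $Y\in W_0^{1,q}$ with $\|Y\|_{W^{1,q}}\le C\|g\|_{L^q}$ (Bogovskiĭ; see [9, §III.3]). Hence, if $g\in L^q$ has integral zero and compact support in a connected open set, $Y$ can be taken with compact support in that set. The latter statement also holds for smooth $g$ and $Y$ on a connected oriented Riemannian manifold (de Rham).

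**(F3)** (See [2, Chapters 3–5].) Let $R\subset\mathbb C$ be a closed rectangle and $0\le k<1$. Let $\mathcal C,\mathcal S$ be the Cauchy and Beurling transforms. There is $s>2$ with $k\|\mathcal S\|_{L^s\to L^s}<1$. For $\mu,c\in L^\infty$ vanishing off $R$ with $|\mu|\le k$, the function
$$T_\mu c=\mathcal C(I-\mu\mathcal S)^{-1}c\in W^{1,s}_{\rm loc}(\mathbb C)$$
solves $\bar\partial f=\mu\,\partial f+c$. Its supremum and its $(1-2/s)$-Hölder seminorm on $\mathbb C$ are at most $C\|c\|_\infty$. By the Neumann series it depends continuously, in the supremum norm, on $(\mu,c)\in L^\infty\times L^\infty$. The map $\mathrm{id}+T_\mu\mu$ is a quasiconformal homeomorphism of $\mathbb C$. A nonconstant locally uniform limit of such maps, with $k$ fixed, is injective.

**(F4)** Every continuous function on a Jordan arc in $\mathbb C$ is a uniform limit of holomorphic polynomials (Walsh; a special case of Mergelyan's theorem [21, Theorem 20.5]).

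A *pair* on a bounded open set $U$ is an element $(u,J)\in W^{1,p}(U)\times L^q(U;\mathbb R^n)$ with $\operatorname{div}J=0$. A *variation in $U$* is a pair with compact support in $U$; we extend it by zero. For $a>0$ put
$$
G_a(\xi,\eta)=\frac ap|\xi|^p+\frac{a^{1-q}}q|\eta|^q-\xi\cdot\eta,\qquad G=G_1 .
$$
By Young's inequality $G_a\ge0$, with equality exactly when $\eta=aA(\xi)$. Also $G_a(\xi,\eta)=aG(\xi,\eta/a)$.

We call $\int_MG(\nabla u,J)$ the *gap* of the pair on $M$. It is continuous on $W^{1,p}\times L^q$.

The next lemma is the nonlinear form of the Prager–Synge identity [19].

**Lemma 5.** *Let $U$ be bounded and open, $\sigma\in L^\infty_+(U)$, and $(u,J)$ a pair on $U$. Let $v\in u+W^{1,p}_0(U)$ solve $\operatorname{div}(\sigma A(\nabla v))=0$. Then*
$$
\int_UG_\sigma(\nabla u,J)=\int_UG_\sigma(\nabla u,\sigma A(\nabla v))+\int_UG_\sigma(\nabla v,J).\tag{1}
$$
*Consequently, let $(u_j,J_j)$ be pairs with $\int_UG_\sigma(\nabla u_j,J_j)\to0$. Suppose $J_j=\sigma A(\xi)$ on a measurable set $M$, for a fixed $\xi\in L^p(M;\mathbb R^n)$. Then the corresponding solutions satisfy $\nabla v_j\to\xi$ in $L^p(M)$.*

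*Proof.* Put $J'=\sigma A(\nabla v)$. Since $G_\sigma(\nabla v,J')=0$, the right side of (1) minus the left side equals $\int(J-J')\cdot\nabla(u-v)$. This vanishes because $J-J'$ is divergence free and $u-v\in W_0^{1,p}$.

The function $G(\xi',A(\xi))$ is continuous and $p$-homogeneous in $(\xi',\xi)$, and vanishes only when $\xi'=\xi$. By compactness of the unit sphere, for each $\delta>0$ there is $C_\delta$ with
$$|\xi'-\xi|^p\le\delta|\xi|^p+C_\delta\,G(\xi',A(\xi)).$$
By (1), $\int_M\sigma G(\nabla v_j,A(\xi))\to0$, and the last assertion follows. ∎

Note that no bound on the pairs outside $M$ is needed.

## 3. The planar construction

Write $\nabla^\perp=(-\partial_2,\partial_1)$. The next proof uses the classical Beltrami structure of the planar $p$-Laplace equation [1, 15] and a fixed point argument in the style of Bers and Nirenberg.

**Lemma 6.** *Let $R\subset\mathbb R^2$ be a closed rectangle, $w\in C^1(R)$ positive, and $\gamma\subset R$ a Jordan arc. Let $\xi_*:\gamma\to\mathbb R^2\setminus\{0\}$ be continuous and $\delta>0$. There are $v,\psi\in C^1(R)$ with*
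$$\nabla^\perp\psi=wA(\nabla v)\ \text{ in }R,\qquad|\nabla v-\xi_*|<\delta\ \text{ on }\gamma .$$

*Proof.* **Reformulation.** For real $t,\theta\in W^{1,s}(R)$, $s>2$, put
$$e=(\cos\theta,\sin\theta),\qquad e^\perp=(-\sin\theta,\cos\theta),\qquad \xi=\exp(t)\,e.$$
Let $\partial_e=e\cdot\nabla$ and $\partial_\perp=e^\perp\cdot\nabla$. By the chain rule,
$$
\operatorname{curl}\xi=\exp(t)\,(\partial_e\theta-\partial_\perp t),
$$
$$
\operatorname{div}(wA(\xi))=w\exp((p-1)t)\,\big((p-1)\partial_et+\partial_\perp\theta+\partial_e\log w\big).
$$
Set $\kappa=\sqrt{p-1}$ and $H=\kappa t-i\theta$. Both expressions vanish exactly when
$$(\kappa\partial_e+i\partial_\perp)H=-\partial_e\log w.$$
We have $\kappa\partial_e+i\partial_\perp=(\kappa-1)\exp(i\theta)\,\partial+(\kappa+1)\exp(-i\theta)\,\bar\partial$. So the equation is
$$
\bar\partial H=\mu_\theta\,\partial H+c_\theta,\qquad
\mu_\theta=\frac{1-\kappa}{1+\kappa}\exp(2i\theta),\quad c_\theta=-\frac{\exp(i\theta)}{1+\kappa}\,e\cdot\nabla\log w .\tag{2}
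$$
Choose a continuous argument of $\xi_*$ on $\gamma$ and put $H_*=\kappa\log|\xi_*|-i\arg\xi_*$. Since $\xi$ is a continuous function of $H$, it suffices, for each $\delta'>0$, to solve (2) with $\theta=-\operatorname{Im}H$ and $|H-H_*|<\delta'$ on $\gamma$. We then take $v,\psi$ with $\nabla v=\xi$ and $\nabla^\perp\psi=wA(\xi)$.

**A compact family.** For any $\theta\in C(R;\mathbb R)$, extend $\mu_\theta,c_\theta$ by zero and set
$$\chi_\theta=\mathrm{id}+T_{\mu_\theta}\mu_\theta,\qquad f_\theta=T_{\mu_\theta}c_\theta .$$
Here $|\mu_\theta|\le|1-\kappa|/(1+\kappa)<1$, and $\|c_\theta\|_\infty$ is bounded independently of $\theta$. By (F3), the map $\theta\mapsto(\chi_\theta,f_\theta)\in C(R;\mathbb C)^2$ is continuous, and the closure $\mathcal K$ of its range is compact.

If $(\chi,f)\in\mathcal K$, then $\chi$ is injective. Indeed, it is the restriction of a locally uniform limit on $\mathbb C$ of maps $\chi_\theta$. That limit differs from the identity by a bounded function, so it is nonconstant.

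**The fixed point.** For $(\chi,f)\in\mathcal K$, the set $\chi(\gamma)$ is a Jordan arc. By (F4) there is a polynomial $P$ with
$$\sup_\gamma|f+P\circ\chi-H_*|<\delta' .$$
For fixed $P$ this condition is open in $(\chi,f)$. Cover $\mathcal K$ by finitely many such open sets, with polynomials $P_i$, and take a subordinate continuous partition of unity $\lambda_i$ on $\mathcal K$. Define
$$
H_\theta=f_\theta+\sum_i\lambda_i(\chi_\theta,f_\theta)\,P_i\circ\chi_\theta .
$$
The numbers $\lambda_i(\chi_\theta,f_\theta)$ do not depend on the point of $R$. Hence $H_\theta\in W^{1,s}(R)$ solves the linear equation (2) with coefficients $\mu_\theta,c_\theta$. By convexity, $|H_\theta-H_*|<\delta'$ on $\gamma$.

The map $\theta\mapsto-\operatorname{Im}H_\theta$ is continuous on $C(R;\mathbb R)$ and factors continuously through $\mathcal K$. Its range is therefore relatively compact, and Schauder's theorem gives a fixed point. ∎

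**Lemma 7.** *Let $R=(r_1,r_2)\times(z_1,L)$ and $z_1<\ell<L$. Let $u,\psi,w\in C^1(\overline R)$ with $w>0$, and let $\varepsilon>0$. There are Lipschitz functions $\varphi,\beta$ with compact support in $R$ such that*
$$
\int_{R\cap\{x_2<\ell\}}w\,G\big(\nabla(u+\varphi),\,w^{-1}\nabla^\perp(\psi+\beta)\big)<\varepsilon .
$$

*Proof.* For small $d>0$ let $R_d=[r_1+d,r_2-d]\times[z_1+d,\ell]$. Let $\gamma$ be the arc formed by its left, bottom and right sides, with unit tangent $\tau$ and unit normal $\nu$. Constants $C$ below do not depend on $d$ or $j$.

Away from the corners, define $\xi_0$ on $\gamma$ by
$$\xi_0\cdot\tau=\nabla u\cdot\tau,\qquad wA(\xi_0)\cdot\nu=\nabla^\perp\psi\cdot\nu .$$
For each $a$, the function $s\mapsto(a^2+s^2)^{(p-2)/2}s$ is an increasing bijection of $\mathbb R$. Its modulus is at least $c|s|^{p-1}$ when $|s|\ge|a|$. Thus $\xi_0$ is well defined and piecewise continuous, with $|\xi_0|\le C$.

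Approximate $\xi_0$ in $L^1(\gamma)$ by uniformly bounded, continuous, piecewise linear fields. After adding small constant vectors, these fields have no zeros. Lemma 6 then gives $v_j,\psi_j\in C^1(R_d)$ with
$$\nabla^\perp\psi_j=wA(\nabla v_j)\text{ in }R_d,\qquad |\nabla v_j|\le C\text{ on }\gamma,\qquad\nabla v_j\to\xi_0\text{ in }L^1(\gamma).$$
The tangential derivatives of $v_j-u$ and $\psi_j-\psi$ on $\gamma$ are bounded by $C$ and tend to zero in $L^1(\gamma)$. After adding constants, both differences tend to zero uniformly on $\gamma$. Fix $j$ so that both have modulus at most $d$ there.

Let $\pi$ be the nearest-point projection onto $R_d$, and let $\lambda=(1-2\operatorname{dist}(\cdot,R_d)/d)_+$. Put
$$\varphi=\lambda\cdot(v_j-u)\circ\pi,\qquad\beta=\lambda\cdot(\psi_j-\psi)\circ\pi .$$
These functions are Lipschitz, with compact support in $R$ when $d$ is small.

On $R_d$ the integrand vanishes. The rest of $R\cap\{x_2<\ell\}$ has area at most $Cd$ and is mapped by $\pi$ into $\gamma$. So $|\nabla\varphi|+|\nabla\beta|\le C$ there, and the integral is at most $Cd$. ∎

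## 4. Moving the gap along needles

**Lemma 8.** *Let $Q=\omega\times(0,L)$, where $\omega\subset\mathbb R^{n-1}$ is an open box, and let $0<\ell<L$. To any pair on $Q$ one can add a variation in $Q$ that makes the gap on $\omega\times(0,\ell)$ arbitrarily small.*

*Proof.* Write $m=n-1$ and $x=(y,z)\in\mathbb R^m\times\mathbb R$. Let $(u,J)$ be the pair, and fix $\varepsilon>0$.

**Step 1: we may assume that the pair is smooth on $\overline Q$.** Choose boxes $Q'\Subset Q''\Subset Q$ such that $Q'$ meets $\{z=\ell\}$ and the gap on $Q\setminus Q'$ is less than $\varepsilon$. Let $\zeta\in C_c^\infty(Q'')$ equal $1$ near $\overline{Q'}$, and let $u^\delta,J^\delta$ be mollifications.

The function $\nabla\zeta\cdot(J^\delta-J)$ has integral zero. By (F2) it equals $\operatorname{div}Y^\delta$, with $Y^\delta\to0$ in $W_0^{1,q}(Q''\setminus\overline{Q'})$. Add the variation
$$\big(\zeta(u^\delta-u),\ \zeta(J^\delta-J)-Y^\delta\big).$$
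The new pair equals $(u^\delta,J^\delta)$ on $Q'$. For small $\delta$, its gap on $Q\setminus Q'$ is still less than $\varepsilon$. So it suffices to treat a smooth pair on $Q'$, which we rename $Q$.

If $n=2$, write $J=\nabla^\perp\psi$ and apply Lemma 7 with $w=1$. From now on $n\ge3$.

**Step 2: the top face may be ignored.** It suffices to add a pair $(\varphi,X)$ that vanishes near the lateral faces and the bottom. Indeed, take a smooth $\zeta(z)$ equal to $1$ near $[0,\ell]$ and to $0$ near $L$. Then $\operatorname{div}(\zeta X)=\zeta'X_n$ has integral zero and compact support in $\omega\times(\ell,L)$. By (F2) it equals $\operatorname{div}Y$ with $Y$ compactly supported there. Now $(\zeta\varphi,\zeta X-Y)$ is a variation that agrees with $(\varphi,X)$ for $z<\ell$.

**Step 3: make the error vertical.** Choose $X_0\in C_c^\infty(Q;\mathbb R^n)$ so close to $A(\nabla u)-J$ in $L^q$ that $J_0=J+X_0$ satisfies
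$$\int_QG(\nabla u,J_0)<\varepsilon .\tag{3}$$
Put
$$b(y,z)=-\int_0^z\operatorname{div}X_0(y,s)\,ds,\qquad J_1=J_0+b\,e_n.$$
Then $\operatorname{div}J_1=0$. Both $X_0$ and $b$ vanish outside $\omega_0\times[z_0,L]$, for some compact $\omega_0\subset\omega$ and some $z_0\in(0,\ell)$.

Fix an open set $\omega_1$ with $\omega_0\subset\omega_1\Subset\omega$. Fix $\lambda\in C^\infty(\overline Q;[0,1])$ that equals $1$ on $\omega_1\times[z_0/2,L]$ and vanishes near the lateral faces and the bottom.

We now introduce two small parameters, first $\alpha\in(0,1/8)$ and then $h>0$. Constants $C$ depend on neither. Constants $C_\alpha$ do not depend on $h$.

**Step 4: collapse thin tubes onto their axes.** Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\eta$ be the smooth $\mathbb Z^m$-periodic field with
$$\eta(Y)=-\vartheta(|Y|/\alpha)\,Y\qquad\text{for }Y\in[-\tfrac12,\tfrac12]^m.$$
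Define
$$P(y,z)=\big(y+h\lambda(y,z)\,\eta(y/h),\,z\big).$$
For small $h$, the map $P$ sends $Q$ into $Q$ and satisfies $|DP|\le C$. It is the identity near the lateral faces and the bottom. It is also the identity outside
$$U_h=\{(y,z)\in Q:\operatorname{dist}(y,h\mathbb Z^m)\le2\alpha h\},\qquad |U_h|\le C\alpha^m .$$

Put
$$u_2=u\circ P,\qquad J_2=(\operatorname{adj}DP)\,J_1\circ P.$$
The Piola identity, valid for every smooth map, gives $\operatorname{div}J_2=(\det DP)(\operatorname{div}J_1)\circ P=0$.

Let $\Delta=\det(I+D\eta)$. This periodic function has mean $1$, because the determinant is a null Lagrangian, and it vanishes for $|Y|\le\alpha$. For small $h$ we have $\lambda=1$ near the support of $b\circ P$. There $DP=\operatorname{diag}(I+D\eta(y/h),1)$. Hence
$$
J_2=(\operatorname{adj}DP)\,J_0\circ P+(b\circ P)\,\Delta(y/h)\,e_n.\tag{4}
$$

**Step 5: concentrate the vertical error in hollow needles.** Choose a radial function $\rho\in C_c^\infty(\{\alpha/4<|Y|<\alpha/2\})$ with integral $1$. Let $\Theta(s)=\int_0^s\rho(t)t^{m-1}dt$, where $\rho(t)$ denotes its radial profile. Then extend $\rho$ periodically.

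There is a smooth periodic field $\Phi$ with
$$
\operatorname{div}\Phi=\rho-\Delta,\qquad\Phi(Y)=\Theta(|Y|)\,|Y|^{-m}Y\quad\text{for }|Y|\le\alpha/2 .\tag{5}
$$
To see this, let $\Phi_0$ be the periodization of $\vartheta(|Y|/\alpha)\Theta(|Y|)|Y|^{-m}Y$. The function $\rho-\Delta-\operatorname{div}\Phi_0$ has mean zero and vanishes for $|Y|\le\alpha$. By (F2) it is the divergence of a smooth field with compact support in the connected manifold $\mathbb T^m\setminus\{|Y|\le\alpha/2\}$. Add that field to $\Phi_0$.

Now set
$$W=h\,(b\circ P)\,\Phi(y/h),\qquad J_3=J_2+(-\partial_zW,\ \operatorname{div}_yW).$$
Then $\operatorname{div}J_3=0$, and $(u_2,J_3)=(u,J)$ near the lateral faces and the bottom. By (4) and (5),
$$
\big|J_3-(\operatorname{adj}DP)\,J_0\circ P-(b\circ P)\,\rho(y/h)\,e_n\big|\le C_\alpha h .\tag{6}
$$

For each of the finitely many $y_k\in h\mathbb Z^m$ with $\overline B(y_k,\alpha h)\subset\omega_1$, define the hollow needle
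$$S_k=\{\alpha h/4<|y-y_k|<\alpha h/2,\quad z_0/2<z<L\}.$$
These sets are disjoint. For small $h$, the term $(b\circ P)\rho(y/h)$ vanishes outside their union.

Consequently, off $U_h$ we have $u_2=u$ and $|J_3-J_0|\le C_\alpha h$. On $U_h\setminus\bigcup S_k$ we have $|\nabla u_2|+|J_3|\le C+C_\alpha h$. With (3), this gives
$$\limsup_{h\to0}\int_{Q\setminus\bigcup S_k}G(\nabla u_2,J_3)\le\varepsilon+C\alpha^m .$$
Fix $\alpha$, and then $h$, so that the integral is less than $2\varepsilon$.

**Step 6: solve inside the needles.** On $S_k$ we have $P(y,z)=(y_k,z)$. Thus $DP$ has rank $1\le n-2$, so $\operatorname{adj}DP=0$ and $J_2=0$. Put $r=|y-y_k|$ and $e_r=(y-y_k)/r$. By (5), on $S_k$,
$$
u_2=u(y_k,z),\qquad J_3=r^{1-m}\big(-\partial_z\psi\,e_r+\partial_r\psi\,e_n\big),\qquad\psi=h^m\,b(y_k,z)\,\Theta(r/h).
$$
So the pair is exactly axisymmetric on $S_k$.

Apply Lemma 7 in the variables $(r,z)\in(\alpha h/4,\alpha h/2)\times(z_0/2,L)$, with $w=r^{m-1}$. The resulting functions $\varphi,\beta$ define
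$$\big(\varphi(r,z),\ r^{1-m}(-\partial_z\beta\,e_r+\partial_r\beta\,e_n)\big).$$
This is a variation in $S_k$, since its second component is $(-\partial_zW',\operatorname{div}_yW')$ for the Lipschitz field $W'=r^{1-m}\beta e_r$.

After adding it, the gap on $S_k\cap\{z<\ell\}$ equals $|\mathbb S^{m-1}|$ times the integral in Lemma 7. We can make the sum of these gaps less than $\varepsilon$. The total gap on $\omega\times(0,\ell)$ is then less than $3\varepsilon$. ∎

We shall use the following observation twice.

**Grid observation.** Let $O$ be connected and open, $F\subset O$ compact, and $B\subset O$ a ball. Every sufficiently fine cubic grid has a finite family of closed cubes contained in $O$ which is connected through common faces, includes all cubes meeting $F$, and includes a cube inside $B$. Indeed, take the cubes that meet a fixed connected open set $O'\Subset O$ containing $F$ and the centre of $B$.

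**Proposition 9 (transport of the gap).** *Let $O$ be bounded, connected and open, $B\subset O$ a ball, and $a,\varepsilon>0$. For every pair $(u,J)$ on $O$ there is a variation $(\varphi,X)$ in $O$ with*
$$\int_{O\setminus B}G_a\big(\nabla(u+\varphi),J+X\big)<\varepsilon .$$

*Proof.* Replacing $J$ by $J/a$, we may assume $a=1$. Choose a compact $F\subset O$ such that the gap on $O\setminus F$ is less than $\varepsilon/2$, and take cubes as in the grid observation. Number them $Q_0,\dots,Q_k$ so that $Q_0\subset B$ and each $Q_i$ with $i\ge1$ shares a face with some $Q_{i'}$, $i'<i$.

For $i=k,k-1,\dots,1$, apply Lemma 8 to the current pair on the box $\operatorname{int}(Q_i\cup Q_{i'})$, making the gap on $Q_i$ less than $\varepsilon/(2k)$. Later steps involve only cubes of smaller index, so they do not change the pair on $Q_i$. Nothing changes outside the cubes. ∎

## 5. Proof of Theorem 1

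**Lemma 10.** *Let $K\subset L$ be compact sets such that every component of $\mathbb R^n\setminus K$ contains a point outside $L$. Then every function $u$ that is $p$-harmonic near $K$ is a $C^1(K)$ limit of functions that are $p$-harmonic near $L$.*

*Proof.* As in Runge's argument, we first confine the singularities and then push them away. The first stage gives a solution on a *connected* neighbourhood of $K$, which we need in order to control additive constants.

**Setup.** After multiplying by a cutoff, we may assume that $u\in C_c^1(\mathbb R^n)$ is $p$-harmonic outside a compact set $S$ disjoint from $K$. Enlarge $S$ to be the closure of a smooth bounded open set, still disjoint from $K$. It meets finitely many components $W_1,\dots,W_s$ of $\mathbb R^n\setminus K$.

Apply the grid observation, with one common grid, to each $W_i$, the compact set $S\cap W_i$, and a ball in $W_i\setminus L$. Choose a spanning tree for the face adjacency in each family. For small $\delta>0$, let $T_i^\delta$ be the union, over the edges $\{Q,Q'\}$ of the $i$-th tree, of the boxes
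$$\{x\in Q\cup Q':\operatorname{dist}(x,\partial(Q\cup Q'))\ge\delta\}.$$
Put $T^\delta=\bigcup_iT_i^\delta$. As $\delta\downarrow0$ these sets increase, and $|S\setminus T^\delta|\to0$.

The $T_i^\delta$ are disjoint thickened trees, hence disjoint contractible compact polyhedra. By Alexander duality, $\mathbb R^n\setminus T^\delta$ is connected. Let $D$ be an open ball containing $L$ and all the cubes. Then $D\setminus T^\delta$ is connected and contains $K$.

**Confining the singularities.** Let $U_\delta=D\setminus(S\cap T^\delta)$. Let $f_\delta\in u+W_0^{1,p}(U_\delta)$ be $p$-harmonic in $U_\delta$, and extend it by $u$ to $D$. By minimality, $f_\delta-u$ is bounded in $W^{1,p}_0(D)$.

Any weak limit $g$ of $f_\delta-u$, as $\delta\to0$, vanishes a.e. on $S$. Since $\partial S$ is smooth, $g\in W_0^{1,p}(D\setminus S)$. By (F1), $u+g$ is $p$-harmonic in $D\setminus S$. Uniqueness for the Dirichlet problem gives $g=0$. Using (F1) again, $f_\delta\to u$ in $C^1(K)$.

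It therefore suffices to approximate $f=f_\delta$ for a fixed $\delta$. This function is $p$-harmonic in $D\setminus T^\delta$.

**Pushing them away.** Let $O_i=\operatorname{int}T_i^{\delta/2}$ and $O=\bigcup O_i$. Each $O_i$ is connected and contains $T_i^\delta$. Choose balls $B_i'\Subset B_i\Subset O_i\setminus L$.

Let $\zeta$ be smooth, equal to $0$ near $T^\delta$ and to $1$ outside a compact subset of $O$. Then
$$g_0=\operatorname{div}(\zeta A(\nabla f))=\nabla\zeta\cdot A(\nabla f)$$
lies in $L^q$ and has compact support in $O$. Pick $\rho_i\in C_c^\infty(B_i')$ with $\int\rho_i=\int_{O_i}g_0$. By (F2), $g_0-\sum\rho_i=\operatorname{div}Y$ with $Y$ compactly supported in $O$.

Thus $(f,\zeta A(\nabla f)-Y)$ is a pair on $D\setminus\bigcup\overline{B_i'}$. Outside $O$ it equals $(f,A(\nabla f))$, and so has zero gap there.

Apply Proposition 9 in each $O_i\setminus\overline{B_i'}$, with a ball contained in $B_i\setminus\overline{B_i'}$. We obtain pairs on
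$$U=D\setminus\textstyle\bigcup\overline{B_i}\supset L$$
whose gaps on $U$ tend to zero, and which equal $(f,A(\nabla f))$ outside $O$. Lemma 5 gives $p$-harmonic functions $v_j$ on $U$ with $\nabla v_j\to\nabla f$ in $L^p(D\setminus T^{\delta/2})$.

The set $D\setminus T^{\delta/2}$ is open and connected. By the Poincaré inequality and (F1), there are constants $c_j$ such that $v_j-c_j\to f$ in $C^1_{\rm loc}$ on this set. In particular the convergence holds in $C^1(K)$. ∎

*Proof of Theorem 1.* Put $K_0=K$, and for $j\ge1$ put
$$K_j=\{x:\ |x|\le j+j_0,\ \operatorname{dist}(x,\mathbb R^n\setminus V)\ge1/(j+j_0)\},$$
with $j_0$ so large that $K\subset K_1$. The interiors of these compact sets exhaust $V$. Every component of $\mathbb R^n\setminus K_j$ is unbounded or contains a point outside $V$, so it contains a point outside $K_{j+1}$.

Starting from $u_0=u$, Lemma 10 gives functions $u_{j+1}$, $p$-harmonic near $K_{j+1}$, with
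$$\|u_{j+1}-u_j\|_{C^1(K_j)}<2^{-j-1}\varepsilon.$$
They converge in $C^1_{\rm loc}(V)$ to the required function $v$. ∎

## 6. Proofs of Theorems 2–4

We use the standard fact that removing a relatively closed $\mathcal H^{n-1}$-null set does not disconnect a connected open set.

**Lemma 11.** *Let $\sigma$ be simple in a corridor $O$, with window $N$. Let $B\Subset O$ be a ball such that $\sigma$ is constant near $\overline B$, and let $\varepsilon>0$. There is a smooth pair $(u,J)$, compactly supported in $O\cup N$, with*
$$(\nabla u,J)=(e_1,\sigma e_1)\ \text{ on }B,\qquad\int_OG_\sigma(\nabla u,J)<\varepsilon .$$
*In particular $u\in\mathcal D_\Gamma$, and $\nabla u$ and $J$ vanish on $\Omega\setminus O$.*

*Proof.* Consider the open set of points of $O$ near which $\sigma$ is constant, and call its components *cells*. Each jump point has arbitrarily small cylindrical neighbourhoods that the interface splits into two connected *sides*. Call two cells adjacent if they contain the two sides of such a cylinder.

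Since $O\setminus S$ is connected, any two cells are joined by a finite chain of adjacent cells. Choose a chain of distinct cells $C_0,\dots,C_k$ with $\overline B\subset C_0$ and $N\cap\Omega\subset C_k$. For $i<k$, let $Z_i$ be a cylinder joining $C_i$ to $C_{i+1}$, and let $B_i\subset Z_i\cap C_{i+1}$ be a ball. Put $Z_k=N$, and let $B_k\subset N\setminus\overline\Omega$ be a ball. Let $a_i$ be the value of $\sigma$ on $C_i$.

Take $\zeta\in C_c^\infty(C_0)$ equal to $1$ near $\overline B$, and start with the pair
$$u=\zeta x_1,\qquad J=a_0\big(\partial_2(\zeta x_2),-\partial_1(\zeta x_2),0,\dots,0\big).$$
For $i=0,\dots,k$, apply Proposition 9 with $a=a_i$ and the ball $B_i$, in the connected open set $(C_i\cup Z_i)\setminus\overline B$.

Step $i$ makes $\int_{C_i}G_\sigma(\nabla u,J)<\varepsilon/(k+1)$, and later steps do not alter the pair on $C_i$. The final pair is unchanged near $\overline B$ and vanishes a.e. on $O\setminus\bigcup C_i$. Mollifying it at a small scale completes the proof. ∎

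*Proof of Theorem 2.* Apply Lemma 5 on $\Omega$ to the pairs of Lemma 11, with $\varepsilon\to0$. This gives solutions $\tilde v_j$ with boundary values in $\mathcal D_\Gamma$ such that
$$\nabla\tilde v_j\to e_1\text{ in }L^p(B),\qquad\delta_j:=\int_{\Omega\setminus O}|\nabla\tilde v_j|^p\to0.$$
By homogeneity, $v_j=(\delta_j+1/j)^{-1/(2p)}\,\tilde v_j$ are solutions, and they have the stated properties. ∎

**Proposition 12 (converse monotonicity).** *Let $\sigma_0,\sigma_1:\Omega\to[0,\infty]$ be measurable. Suppose $\sigma_0$ is simple in a corridor $O$, and $\sigma_1\ne\sigma_0$ on a subset of $O$ of positive measure.*

*(a) If $\sigma_1\ge\sigma_0$ in $O$, then $\mathcal E_{\sigma_1}(f)>\mathcal E_{\sigma_0}(f)$ for some $f\in\mathcal D_\Gamma$.*

*(b) If $\sigma_1\le\sigma_0$ in $O$, then $\mathcal E_{\sigma_1}(f)<\mathcal E_{\sigma_0}(f)$ for some $f\in\mathcal D_\Gamma$.*

Nothing is assumed about either weight outside $O$.

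*Proof.* The cells of $\sigma_0$ cover $O$ up to a null set. So some ball $B$, with closure in a cell, meets $\{\sigma_1\neq\sigma_0\}$ in positive measure. Take $(u,J)$ from Lemma 11 for $\sigma_0$, $B$ and $\varepsilon$.

For every $v\in u+W_0^{1,p}(\Omega)$ we have $\int_OJ\cdot\nabla v=\int_OJ\cdot\nabla u$. Young's inequality, and the use of $u$ as a competitor, therefore give
$$
\int_OJ\cdot\nabla u-\frac1q\int_O\sigma^{1-q}|J|^q\ \le\ \frac1p\mathcal E_\sigma(u)\ \le\ \frac1p\int_O\sigma|\nabla u|^p.\tag{7}
$$
The upper bound holds for every $\sigma$. The lower bound holds whenever $\sigma$ has a positive lower bound on $O$, with $\infty^{1-q}=0$. In particular $\mathcal E_{\sigma_0}(u)<\infty$.

In case (a), use the lower bound for $\sigma_1$ and the upper bound for $\sigma_0$:
$$
\frac1p\big(\mathcal E_{\sigma_1}(u)-\mathcal E_{\sigma_0}(u)\big)\ge-\varepsilon+\frac1q\int_O(\sigma_0^{1-q}-\sigma_1^{1-q})|J|^q\ge-\varepsilon+\frac1q\int_B(\sigma_0^{1-q}-\sigma_1^{1-q})\,\sigma_0^q .
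$$
In case (b), use the upper bound for $\sigma_1$ and the lower bound for $\sigma_0$:
$$
\frac1p\big(\mathcal E_{\sigma_1}(u)-\mathcal E_{\sigma_0}(u)\big)\le\varepsilon-\frac1p\int_O(\sigma_0-\sigma_1)|\nabla u|^p\le\varepsilon-\frac1p\int_B(\sigma_0-\sigma_1).
$$
In each case the integral over $B$ is positive and independent of $\varepsilon$. Take $\varepsilon$ small and $f=u$. ∎

*Proof of Theorem 3.* The forward implication holds because $\mathcal E_\sigma$ is monotone in $\sigma$.

Conversely, suppose $\sigma$ is not a.e. equal to $1$ in $O$. We first find a corridor $O'\subset O$ on which $\sigma-1$ has one sign and is not a.e. zero. Shrink the window $N$ so that $\sigma-1$ has one sign on $N\cap\Omega$. If it is not a.e. zero there, take $O'=N\cap\Omega$.

Otherwise let $W$ be the component of $O\setminus\operatorname{ess\,supp}(\sigma-1)$ containing $N\cap\Omega$. Since $W\ne O$, there is a point $x\in O\cap\partial W$, and it belongs to the essential support. Take $O'=W\cup B(x,r)$ with $r$ small.

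If $\sigma\ge1$ on $O'$, Proposition 12(a) gives $f$ with $\mathcal E_\sigma(f)>\mathcal E_{O,\infty}(f)$. If $\sigma\le1$ on $O'$, part (b) gives $f$ with $\mathcal E_\sigma(f)<\mathcal E_{O,0}(f)$. In both cases the test fails.

The last assertion follows because, under its hypotheses, $\Omega\setminus D$ is itself a corridor. ∎

*Proof of Theorem 4.* Two dense relatively open subsets of $\Gamma$ intersect. So there is a window $N$ such that both weights are constant on $N\cap\Omega$. By Proposition 12 these constants agree.

Let $S_i$ be the exceptional set and $\Sigma_i$ the set of jump points of $\sigma_i$. The open set $\Omega'=\Omega\setminus(S_0\cup S_1)$ is connected. Consider the open set of points of $\Omega'$ near which $\sigma_0=\sigma_1$ a.e., and let $W$ be its component containing $N\cap\Omega$.

Suppose $W\ne\Omega'$, so that $F=\Omega'\cap\partial W$ is nonempty. We claim that near some $x\in F$, the function $\sigma_1-\sigma_0$ takes at most two values, one of which is $0$.

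*Case 1: some $x\in F$ lies outside $\Sigma_0\cap\Sigma_1$.* Near $x$, one weight is constant and the other takes at most two values. They agree on $W$, so the claim holds.

*Case 2: $F\subset\Sigma_0\cap\Sigma_1$.* Fix $x\in F$. Take cylinders $Z_i\subset\Omega'$ around $x$, each split into two sides by $\Sigma_i$. Pick $y\in W\cap Z_0\cap Z_1$ outside $\Sigma_0\cup\Sigma_1$, and let $Z_i^+$ be the side containing $y$.

Each $Z_i^+$ is connected, meets $W$ and misses $F$, so it lies in $W$. Hence both weights equal one constant $a$ on $Z_0^+\cup Z_1^+$. On the other side of $Z_i$, the weight $\sigma_i$ is a constant different from $a$. Thus $Z_0^+$ and $Z_1^+$ coincide up to a null set within $Z_0\cap Z_1$. On the rest of $Z_0\cap Z_1$ both weights are a.e. constant. This proves the claim.

For small $r$, the function $\sigma_1-\sigma_0$ therefore has one sign in the corridor $W\cup B(x,r)$. It is not a.e. zero there, because $x\notin W$. This contradicts Proposition 12. Hence $W=\Omega'$. ∎

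## 7. The two sides of the probe method

Following [13], a *needle* with tip $x$ is an injective piecewise linear path $\gamma:[0,1]\to\overline\Omega$ with $\gamma(0)\in\partial\Omega$, $\gamma((0,1])\subset\Omega$ and $\gamma(1)=x$. We also write $\gamma$ for its image.

Let $F_x(y)=|y-x|^{(p-n)/(p-1)}$ if $p\neq n$, and $F_x(y)=\log|y-x|$ if $p=n$. Then $\operatorname{div}A(\nabla F_x)$ is a nonzero multiple of $\delta_x$. A *needle sequence* is a sequence of $p$-harmonic functions $v_j\in W^{1,p}(\Omega)$ with $v_j\to F_x$ in $C^1_{\rm loc}(\Omega\setminus\gamma)$.

**Corollary 13.** *Every needle has a needle sequence. Moreover, let $D\Subset\Omega$ be open, and let $\sigma\in L_+^\infty(\Omega)$ equal $1$ off $D$. Assume that, for some $c>0$, either $\sigma\ge1+c$ on $D$ or $\sigma\le1-c$ on $D$. For any needle sequence put $I_j=\mathcal E_\sigma(v_j)-\mathcal E_1(v_j)$.*

*(A) If $\gamma\cap\overline D=\emptyset$, then $I_j$ is bounded.*

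*(B) If $\gamma\cap D\ne\emptyset$, then $|I_j|\to\infty$.*

*Proof.* Let $K_j=\{y:\operatorname{dist}(y,\gamma\cup(\mathbb R^n\setminus\Omega))\ge1/j\}$. Every component of its complement is open and meets $\mathbb R^n\setminus\Omega$, so it contains a point outside $\overline\Omega$. Lemma 10, with $K=K_j$ and $L=\overline\Omega$, gives a needle sequence.

Apply the argument for (7) on $\Omega$ to the pair $(v_j,A(\nabla v_j))$. This gives the monotonicity inequality of [5]:
$$(p-1)\int_D(1-\sigma^{1-q})|\nabla v_j|^p\le I_j\le\int_D(\sigma-1)|\nabla v_j|^p .$$
So $|I_j|$ is comparable to $\int_D|\nabla v_j|^p$, which proves (A).

For (B), choose $t\in(0,1)$ and a ball $B\subset D\setminus\{x\}$ centred at $\gamma(t)$. Suppose $\int_B|\nabla v_j|^p$ is bounded along a subsequence. Since $v_j\to F_x$ off $\gamma$, the Poincaré inequality and (F1) show that this subsequence converges to $F_x$ in $C^1_{\rm loc}(B)$.

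For small $\delta$, it therefore converges in $C^1_{\rm loc}$ off the two disjoint arcs $\gamma_1=\gamma([0,t-\delta])$ and $\gamma_2=\gamma([t+\delta,1])$. Take $\zeta\in C_c^\infty(\Omega\setminus\gamma_1)$ equal to $1$ near $\gamma_2$. Then
$$0=\int A(\nabla v_j)\cdot\nabla\zeta\ \longrightarrow\ \int A(\nabla F_x)\cdot\nabla\zeta\ne0,$$
a contradiction. ∎

**Scope.** The results are qualitative; we give no bound on the size of the boundary data. The needles use exact rotational symmetry, so we do not claim localized potentials for general variable background weights.

## References

1. G. Aronsson, *On certain p-harmonic functions in the plane*, Manuscripta Math. 61 (1988).
2. K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.
3. T. Brander, B. Harrach, M. Kar, M. Salo, *Monotonicity and enclosure methods for the p-Laplace equation*, SIAM J. Appl. Math. 78 (2018); arXiv:1703.02814.
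4. T. Brander, J. Ilmavirta, M. Kar, *Superconductive and insulating inclusions for linear and non-linear conductivity equations*, Inverse Probl. Imaging 12 (2018).
5. T. Brander, M. Kar, M. Salo, *Enclosure method for the p-Laplace equation*, Inverse Problems 31 (2015).
6. V. Candiani, J. Dardé, H. Garde, N. Hyvönen, *Monotonicity-based reconstruction of extreme inclusions in electrical impedance tomography*, SIAM J. Math. Anal. 52 (2020).
7. C. I. Cârstea, A. Feizmohammadi, *Two uniqueness results in the inverse boundary value problem for the weighted p-Laplace equation*, 2025.
8. E. DiBenedetto, *$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations*, Nonlinear Anal. 7 (1983).
9. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.
10. B. Gebauer, *Localized potentials in electrical impedance tomography*, Inverse Probl. Imaging 2 (2008).
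11. C.-Y. Guo, M. Kar, M. Salo, *Inverse problems for p-Laplace type equations under monotonicity assumptions*, Rend. Istit. Mat. Univ. Trieste 48 (2016).
12. B. Harrach, M. Ullrich, *Monotonicity-based shape reconstruction in electrical impedance tomography*, SIAM J. Math. Anal. 45 (2013).
13. M. Ikehata, *Two sides of probe method and obstacle with impedance boundary condition*, Hokkaido Math. J. 35 (2006).
14. M. Ikehata, *Removing small wavenumber constraints in Side B of the Probe Method*, arXiv:2603.21124.
15. T. Iwaniec, J. Manfredi, *Regularity of p-harmonic functions on the plane*, Rev. Mat. Iberoamericana 5 (1989).
16. R. Kohn, M. Vogelius, *Determining conductivity by boundary measurements II. Interior results*, Comm. Pure Appl. Math. 38 (1985).
17. C.-L. Lin, Y.-H. Lin, *A rigidity result for the weighted p-Laplace equation in higher dimensions*, arXiv:2610.05866.
18. G. Piscitelli, V. Mottola, A. Tamburrino, *Monotonicity Principle and "p-Laplace Signature" for tomography in nonlinear elliptic inverse problems*, arXiv:2608.23085.
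19. W. Prager, J. L. Synge, *Approximations in elasticity based on the concept of function space*, Quart. Appl. Math. 5 (1947).
20. D. Qiu, X. Xu, Y. Zhao, T. Zhou, *On an inverse boundary value problem for the weighted p-Laplace equation*, arXiv:2612.07881.
21. W. Rudin, *Real and Complex Analysis*, 3rd ed., McGraw-Hill, 1987.
22. M. Salo, X. Zhong, *An inverse problem for the p-Laplacian: boundary determination*, SIAM J. Math. Anal. 44 (2012).
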